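\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Superrigidity of random groups]{Random groups above density $1/4$ are superrigid and hereditarily incompressible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\begin{abstract}
We prove a Zimmer-type \emph{cocycle superrigidity} theorem for a random group $G$ at density $1/4<d<1/2$ with $m$ relators of length $n$. Over any ergodic probability measure preserving action of $G$, every measurable cocycle into a countable linear group of degree at most $e^{cn}$, over any field, is cohomologous into a finite subgroup. The same holds for cocycles into an independent random group, and into every $e^{cn}$-hyperbolic group given by a presentation of size at most $m^{1-\eta}$. No integrability is assumed. In particular, no subgroup of finite index in $G$ has an infinite image in any of these groups. The exponent of $m$ is best possible.
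\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Random finitely presented groups, introduced by Gromov~\cite{Grom}, share some of the rigidity of lattices in semisimple Lie groups. Kapovich, Schupp and Shpilrain~\cite{KSS} found an analog of Mostow rigidity for generic one-relator groups. Kapovich and Schupp~\cite{KS} proved one for quotients of the modular group by any fixed number of relators. They also showed that such groups have almost no homomorphisms to one another, and that they are ``essentially incompressible'': no presentation is much shorter than the given one. Kapovich~\cite{Kap} has recently proved the Stability Conjecture of \cite{KS}, and with it isomorphism rigidity for few-relator quotients of free groups.

For higher rank lattices, Mostow rigidity is a shadow of two stronger theorems. Margulis superrigidity describes the linear representations of all subgroups of finite index, and Zimmer's cocycle superrigidity~\cite{Zim} does the same for cocycles over measure preserving actions. In this paper we prove theorems of both kinds for random groups.

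The usual counting arguments do not apply here. A homomorphism defined on a $k$-generator group is given by $k$ elements, and one can hope to list the candidates before drawing the relators. A homomorphism defined on a subgroup of huge index can carry far more information than the relators do. This difficulty is real. At densities below $1/6$ a random group has no representation of a given degree with image of order more than two~\cite{KL}, yet it has a subgroup of finite index that maps onto a nonabelian free group~\cite{OW,Agol}.

We fix some terminology in order to state the results.

\begin{conv}[The density model]
Let $F$ be a free group of rank $k\ge2$, let $A$ be the set of its $2k$ generators and their inverses, and put $q=2k-1$. Fix $d$ with $1/4<d<1/2$ and let $m=\lfloor q^{dn}\rfloor$. Let $\tau=(r_1,\dots,r_m)$ be a tuple of independent, uniformly chosen cyclically reduced words of length $n$, and put
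\[
G=G_\tau=F/\langle\langle r_1,\dots,r_m\rangle\rangle .
\]
A property holds for \emph{generic} $\tau$ if its probability tends to $1$ as $n\to\infty$. Generically $G$ is infinite, torsion-free and $O(n)$-hyperbolic, and the letters of $A$ are nontrivial in $G$. This is true at every density below $1/2$; see \cite{Grom,Oll}.
\end{conv}

\begin{defn}[Cocycles]
A \emph{$G$-space} is a standard probability space $(\Omega,\mu)$ with a measure preserving right action of $G$. A \emph{cocycle} into a group $\Lambda$ is a measurable map $\alpha:\Omega\times G\to\Lambda$ with
\[
\alpha(\omega,gh)=\alpha(\omega,g)\alpha(\omega g,h)
\]
almost everywhere. It is \emph{cohomologous into} a subgroup $\Lambda_0$ if there is a measurable $\varphi:\Omega\to\Lambda$ such that $\varphi(\omega)^{-1}\alpha(\omega,g)\varphi(\omega g)\in\Lambda_0$ almost everywhere. We call $\alpha$ \emph{finite} if it is cohomologous into a finite subgroup.
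\end{defn}

Since $G$ is itself hyperbolic, a theorem about hyperbolic targets must exclude those that are built from $\tau$. We do this by counting.

\begin{defn}[Short lists]
Let $0<\eta<1$. An \emph{$\eta$-short list} is a set $\mathcal L_n$, depending on $n$ but not on $\tau$, of at most $\exp(m^{1-\eta})$ groups, each equipped with a set of at most $m$ generators and the resulting word metric.
\end{defn}

Our main result is the following.

\begin{theor}[Cocycle Superrigidity]\label{A}
For every $0<\eta<1$ there is $c=c(k,d,\eta)>0$ such that, given any $\eta$-short lists $\mathcal L_n$, the following hold for generic $\tau$ and every ergodic $G_\tau$-space.
\begin{enumerate}
\item If $\Lambda\in\mathcal L_n$ is $\delta$-hyperbolic with $\delta\le q^{cn}$, then every cocycle into $\Lambda$ is finite.
\item If $\K$ is any field, $N\le q^{cn}$ and $\Lambda\le GL_N(\K)$ is countable, then every cocycle into $\Lambda$ is finite.
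\item If $\K$ is any local field and $N\le q^{cn}$, then every cocycle into $GL_N(\K)$ is cohomologous into a compact subgroup.
\end{enumerate}
\end{theor}

The action, the cocycle, the field and the group $\Lambda$ may all be chosen after $\tau$ is known. The cocycle is only assumed to be measurable, so the theorem applies directly to orbit equivalence relations.

\begin{cor}\label{cor:oe}
Let $\tau$ be generic and let $\Lambda$ be as in part (1) or (2) of Theorem~\ref{A}. Let $\Omega$ be an ergodic $G$-space and let $X$ be a standard Borel space with a free Borel action of $\Lambda$. Then every measurable map $\phi:\Omega\to X$ that takes $G$-orbits into $\Lambda$-orbits takes almost all of $\Omega$ into one orbit. In particular, $G$ is not measure equivalent to any subgroup of $\Lambda$.
\end{cor}

\begin{proof}
The equation $\phi(\omega g)=\phi(\omega)\alpha(\omega,g)$ defines a cocycle. Let $\varphi$ conjugate it into a finite subgroup $\Lambda_0$. Then $\omega\mapsto\phi(\omega)\varphi(\omega)\Lambda_0$ is an invariant map to the standard Borel space $X/\Lambda_0$, so it is constant almost everywhere.

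A measure equivalence with a subgroup of $\Lambda$ would give a stable orbit equivalence of free ergodic actions~\cite{Fur}. Inducing to $\Lambda$, we would obtain a countable-to-one map $\phi$ as above, defined on a space without atoms. This is impossible.
\end{proof}

Finite $G$-spaces give a version of the homomorphism rigidity of \cite{KS} that holds for all subgroups of finite index at once.

\begin{theor}[Virtual Homomorphism Rigidity]\label{B}
There is $c=c(k,d)>0$ for which the following hold.
\begin{enumerate}
\item For generic $\tau$, every homomorphism from a subgroup of finite index in $G_\tau$ to $GL_N(\K)$, where $\K$ is any field and $N\le q^{cn}$, has finite image.
\item Let $G'$ be a random group independent of $\tau$, with any fixed number of generators and any fixed density below $1/2$, whose relator length $n'$ satisfies $n'\to\infty$ and $n'\le q^{cn}$. With probability tending to $1$, every homomorphism from a subgroup of finite index in $G_\tau$ to $G'$ is trivial, and every cocycle into $G'$ over an ergodic $G_\tau$-space is cohomologous into the trivial subgroup.
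\end{enumerate}
\end{theor}

Define the \emph{size} of a finite presentation as the number of generators plus the total length of the relators. The next theorem says that the information in $\tau$ cannot be removed by passing to a subgroup of finite index, then to an infinite quotient, and then to a hyperbolic overgroup, unless the hyperbolicity constant becomes exponentially large.

\begin{theor}[Hereditary Incompressibility]\label{C}
For every $0<\eta<1$ there is $c>0$ such that the following holds for generic $\tau$. Let $\Pi$ be a finite presentation whose Cayley graph is $q^{cn}$-hyperbolic. Suppose that some subgroup of finite index in $G_\tau$ has a homomorphism with infinite image to the group defined by $\Pi$. Then the size of $\Pi$ exceeds $m^{1-\eta}$. If $\Pi$ has at most $m$ generators, then its Kolmogorov complexity also exceeds $m^{1-\eta}$.
\end{theor}

The given presentation of $G$ has size $k+nm=m^{1+o(1)}$. So the exponent cannot be improved, either here or in the definition of a short list.

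Hyperbolicity is used only to show that a cocycle can be made short. For short cocycles the target is arbitrary.

\begin{theor}[Short Cocycles]\label{D}
Let $\eta$, $c$ and $\mathcal L_n$ be as in Theorem~\ref{A} and let $\tau$ be generic. Let $\alpha$ be a cocycle over an ergodic $G_\tau$-space into any group $\Lambda\in\mathcal L_n$. If $\int|\alpha(\omega,a)|\,d\mu\le q^{cn}$ for every $a\in A$, then $\alpha$ is finite.
\end{theor}

Some lower bound on the density is necessary. A group without property~(T) has a cocycle into $\mathbb Z$ that is not finite~\cite{CW,JS}, and random groups fail (T) for $d<3/14$ by a theorem of Montee~\cite{Mon}. A preprint of Ashcroft~\cite{Ash} asserts this for all $d<1/4$, which would make our range of densities sharp, but an objection to its proof is raised in \cite{KV}. We use neither result.

The closest earlier work is that of Oppenheim~\cite{Opp}. He proved property~(T) for $d>1/4$, and the fixed point property on $L^p$-spaces for $p$ up to a multiple of $\sqrt{n/\log n}$. For $d>1/3$ the range of $p$ is linear in $n$; see \cite{DM} and the account in \cite{Opp}. A hyperbolic group acts properly on $\ell^p$ when $p$ exceeds the conformal dimension of its boundary~\cite{Bou}, so these theorems control homomorphisms from subgroups of finite index to hyperbolic groups of small conformal dimension. That method must stop at the conformal dimension of $G$ itself, which is $O(n)$. It says nothing about an independent copy of $G$.

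For linear targets, Kozma and Lubotzky~\cite{KL} treated representations of $G$ itself in a fixed degree, at every positive density. For $d>1/3$, the fixed point property on nonpositively curved Hilbert manifolds covers square-integrable real and complex cocycles in all degrees; see \cite{FS}. Fixed points on buildings are known in Gromov's graph model~\cite{IKN,NS}. Kharlampovich and Vdovina~\cite{KV} bound the displacement in actions of $G$ itself on hyperbolic spaces, and combine this with a count of presentations. Propositions~\ref{prop:int} and~\ref{prop:energy} give a bound of that kind for measurable cocycles.

We now describe the proof. As in \cite{Opp}, we cut relators into quarters. A cocycle may be arbitrarily complicated, but at a \emph{single point} of $\Omega$ its values on words of length about $n/4$ form a configuration of only $O(q^{n/4})$ points. For $d>1/4$ there are so many more relators than this that their first halves are a fair sample for all such configurations simultaneously. Union bounds over maps from a random graph are familiar from work on nonlinear spectral gaps; see for example \cite{ADTT}. Since the two halves of a relator are mutually inverse in $G$, a short computation then shows that the uniform measure on words of length about $n/2$ is almost invariant under the random walk, as far as distances in the target can detect. This Comparison Theorem is used three times. It makes every cocycle square-integrable. Combined with the growth of multi-step energies, as in \cite{Grom2,IKN}, it bounds the energy. Finally, the same estimate confines the image of the random walk to a small ball for an exponentially long time, which forces a short cocycle to be finite.

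Our results do not decide whether $G$ is residually finite, or even whether it has subgroups of large finite index. Theorem~\ref{A} does not depend on the answer. Nor do they decide whether $G$ is linear in some very large degree. The bound on $N$ enters only through Proposition~\ref{prop:count}, and we expect that it can be dropped.

\begin{conj}
Parts (2) and (3) of Theorem~\ref{A} hold for all $N$ simultaneously.
\end{conj}

\section{Counting configurations in trees, buildings and symmetric spaces}

\begin{conv}[Constants]\label{conv:const}
Decreasing $\eta$ strengthens our theorems, so we assume that $\beta:=d(1-\eta)-1/4>0$. Put
\[
c=\frac{\min\{\beta,d\eta\}}{100},\qquad L=q^{2cn},\qquad \epsilon=L^{-5},\qquad \theta=n^{-30},\qquad B=m^{1-\eta}.
\]
Let $W_t$ be the set of reduced words of length $t$, and let $V=\#W_{\lceil n/4\rceil+2}$. Then
\begin{equation}\label{eq:budget}
nVL^6=o(B),\qquad B=o(m\epsilon^2),\qquad n=o(m\epsilon^6/V).
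\end{equation}
Throughout, $n$ is large, and implied constants and constants $C$ depend only on $k,d,\eta$.

Distances in a metric space are written $|x-y|$, and $|x-y|_s=\min\{|x-y|,s\}$ for $0<s\le\infty$. A space is \emph{$\delta$-hyperbolic} if any four points satisfy
\[
|x-y|+|z-w|\le\max\{|x-z|+|y-w|,\ |x-w|+|y-z|\}+2\delta .
\]
For word metrics we always take $\delta\ge1$.
\end{conv}

\begin{conv}[Spaces of norms]
Let $\K$ be $\mathbb R$, $\mathbb C$, or a complete discretely valued field with a countable dense subset. Let $Y_N(\K)$ be the set of Euclidean, Hermitian or ultrametric norms on $\K^N$, respectively. We use the following standard facts~\cite{BH,Par}. Any two norms $x,x'$ have a common orthogonal basis $(e_i)$. The numbers $\lambda_i=\log(x(e_i)/x'(e_i))$, listed in decreasing order, do not depend on that basis. The formula $|x-x'|^2=\sum\lambda_i^2$ makes $Y_N(\K)$ a complete separable CAT(0) space, on which $GL_N(\K)$ acts continuously by isometries.
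\end{conv}

\begin{defn}[Small spaces]
Let $\mathcal Y$ consist of all metric trees and all spaces $Y_N(\K)$ with $N\le q^{cn}$. A separable metric space is \emph{$\Delta$-small} if each of its subsets of at most $2V+1$ points has a map to a member of $\mathcal Y$ that changes distances by at most $\Delta$.
\end{defn}

By Gromov's tree approximation lemma~\cite[Ch.~2]{GH}, any $2^j+2$ points of a $\delta$-hyperbolic space map to a metric tree with distances changed by at most $2j\delta$. Thus a $\delta$-hyperbolic group is $O(n\delta)$-small.

The next lemma adapts to valuations the count of zero-patterns by R\'onyai, Babai and Ganapathy~\cite{RBG}. The use of lattices to treat all fields at once is due to Nelson~\cite{Nel}.

\begin{lem}\label{lem:patterns}
Let $P_1,\dots,P_u\in\mathbb Z[X_1,\dots,X_v]$ have degree at most $e\ge1$, and let the absolute values of the coefficients of each sum to at most $H\ge1$. Let $J\ge1$. Consider the sets
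\[
S=\{(i,j):|P_i(x)|>t_j\},
\]
where $t_1,\dots,t_J>0$ and $x$ has coordinates in an arbitrary field with an ultrametric absolute value. There are at most $(euJ+1)^{v+J}(1+uJ\log_2H)$ such sets.
\end{lem}

\begin{proof}
For each such $S$ put
\[
g_S=\prod_{(i,j)\in S}P_i\prod_{(i,j)\notin S}Z_j\ \in\ \mathbb Z[X_1,\dots,X_v,Z_1,\dots,Z_J].
\]
Take $x$ and $t_j$ that define $S$. Increasing the $t_j$ slightly, we may assume that no $|P_i(x)|$ equals any $t_j$. Extend the field so that it contains elements $z_j$ with $|z_j|=t_j$. At the point $(x,z)$, each factor of $g_S$ is strictly the larger of the two possible factors. Hence $|g_S(x,z)|>|g_{S'}(x,z)|$ for $S'\ne S$, and $g_S$ is not an integer combination of the other $g_{S'}$.

The $g_S$ are vectors of length at most $H^{uJ}$ in $\mathbb Z^M$, where $M=(euJ+1)^{v+J}$. Choose among them a basis of their real span. It has at most $M$ elements and generates a lattice of covolume at most $H^{uJM}$ in that span. Adjoining the remaining $g_S$ one at a time at least halves the covolume at each step, and the covolume never drops below $1$. The bound follows.
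\end{proof}

\begin{prop}\label{prop:count}
There is a set $\mathcal P$ of at most $e^B$ matrices in $[0,1]^{V\times V}$ with the following property. For all $Y\in\mathcal Y$, all $x_1,\dots,x_V,x'_1,\dots,x'_V\in Y$ and all $0<s<\infty$, the matrix $(|x_i-x'_j|_s/s)$ is entrywise within $\epsilon$ of a member of $\mathcal P$.
\end{prop}

\begin{proof}
In each case we attach to the configuration some data that determine the matrix to within $\epsilon$, and we count the possible data.

In a metric tree the points span a finite tree with at most $4V$ edges. Record its shape with the marked points, and the edge lengths truncated at $s$ and rounded down to multiples of $\epsilon s/(4V)$. There are $\exp(O(nV))$ possibilities.

For $Y_N(\K)$ use a grid of $J=O(N^2/\epsilon)$ real numbers with spacing $\epsilon s/(4N)$ that extends beyond $[-Ns,Ns]$ on both sides. Note that $J\le V$.

Suppose that $\K$ is ultrametric. Extend it to a valued field in which every positive number is an absolute value, with valuation ring $\mathcal O$. For a norm $x$, rescale an orthogonal basis over the larger field so that its vectors have norm $1$, and let $g_x$ be the matrix of the resulting basis. Another choice multiplies $g_x$ on the right by an element of $GL_N(\mathcal O)$. Using a common orthogonal basis, we see that
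\[
\lambda_1+\dots+\lambda_l=\log\max\{|P|:P\text{ is an }l\times l\text{ minor of }g_x^{-1}g_{x'}\}.
\]
Record, for each minor $P$ of each $g_{x_i}^{-1}g_{x'_j}$ and each grid point $\gamma$, whether $|P|>e^\gamma$. This locates each partial sum in a cell of the grid. If some partial sum is in an unbounded cell, then $|x_i-x_j'|\ge s$. Otherwise each $\lambda_l$ is known to within $\epsilon s/(2N)$, and the distance to within $\epsilon s$. The minors are at most $4^NV^2$ integer polynomials in the $2VN^2$ entries of the matrices $g_{x_i}^{-1}$ and $g_{x'_j}$, with $e=2N$ and $H=N^{2N}$. By Lemma~\ref{lem:patterns} there are $\exp(O(nVN^3))$ possibilities, over all fields together.

Suppose that $\K$ is $\mathbb R$ or $\mathbb C$, and view norms as positive definite Hermitian matrices. The polynomial $X\mapsto\det(x_i-(e^{2\gamma}+X)x'_j)$ has only real roots. By Descartes' rule, the signs of its coefficients determine how many $\lambda_l$ exceed $\gamma$. Record these signs for all $i,j$ and all grid points $\gamma$. They determine the matrix to within $\epsilon$ as before. They are the signs of $(N+1)V^2J$ real polynomials of degree at most $2N$ in $2VN^2+J$ variables, the numbers $e^{2\gamma}$ being treated as variables. By Warren's theorem in the form of \cite{PR}, $u$ polynomials of degree at most $e$ in $v$ variables have at most $(Ceu)^v$ sign patterns. So there are $\exp(O(nVN^2))$ possibilities.

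Summing over $N\le q^{cn}$ and using \eqref{eq:budget} completes the proof.
\end{proof}

\section{The Generic Sampling Condition}

\begin{notation}
Let $\sigma_t$ be the uniform probability measure on $W_t$. Let $I$ be the set of integers $t$ with $|t-n/2|\le2$. For $t\in I$ put $t'=\lfloor t/2\rfloor$ and $t''=t-t'$. Each word of $W_t$ is uniquely $y^{-1}z$ with $y\in W_{t'}$ and $z\in W_{t''}$, so we regard measures on $W_t$ as measures on $W_{t'}\times W_{t''}$. Then $\sigma_t$ has uniform marginals and
\begin{equation}\label{eq:prod}
\sigma_t\le2\,\sigma_{t'}\otimes\sigma_{t''}.
\end{equation}
Norms of functions on $W_{t'}$ and $W_{t''}$ refer to the uniform probability measures. We identify each of these two sets with a subset of $\{1,\dots,V\}$.

Let $\rho_t^+$ and $\rho_t^-$ be the empirical distributions of the initial segments of length $t$ of the words $r_i$ and $r_i^{-1}$, respectively. If $r_i=uv$ then $u=v^{-1}$ in $G$. Therefore
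\begin{equation}\label{eq:halves}
\rho_t^+\text{ and }\rho_{n-t}^-\text{ have the same image in }G.
\end{equation}
\end{notation}

Fix an $\eta$-short list $\mathcal L_n$. For $t\in I$ let $\mathcal F_t$ consist of the following functions $W_{t'}\times W_{t''}\to[0,1]$:
\begin{itemize}
\item the functions $1_U(y)1_{U'}(z)\Phi(y,z)^p$, where $U,U'$ are arbitrary subsets, $\Phi\in\mathcal P$ and $p\in\{2,4\}$;
\item the functions $|x_y-x'_z|_{4nL}/(4nL)$, where all $x_y,x'_z$ are elements of length at most $L^6$ in one group $\Lambda\in\mathcal L_n$.
\end{itemize}
This set does not depend on $\tau$, and by \eqref{eq:budget}
\[
\#\mathcal F_t\le 2\cdot4^Ve^B+e^B(2m+1)^{2VL^6}\le e^{2B}.
\]

\begin{defn}[Sampling condition]\label{defn:Q}
The tuple $\tau$ satisfies the \emph{sampling condition} if the letters of $A$ are nontrivial in $G_\tau$ and the following hold for all $t\in I$ and $\rho=\rho_t^\pm$.
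\begin{enumerate}
\item[(S1)] $|(\rho-\sigma_t)(\Phi)|\le\epsilon$ for every $\Phi\in\mathcal F_t$.
\item[(S2)] The densities of the two marginals of $\rho$ with respect to the uniform measures lie between $1-\epsilon$ and $1+\epsilon$.
\item[(S3)] $|(\rho-\sigma_t)(\phi\otimes\psi)|\le\epsilon\|\phi\|_r\|\psi\|_{r'}$ for all real functions $\phi,\psi$, where $r\in\{4/3,2,4\}$ and $1/r+1/r'=1$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:generic}
The sampling condition is generic, uniformly in the choice of $\mathcal L_n$.
\end{prop}

\begin{proof}
The matrix that records which letters may follow which in a reduced word is symmetric, with the simple eigenvalue $q$ and all other eigenvalues $\pm1$. So each word of $W_t$ has $q^{n-t+1}/(2k)+O(1)$ completions to a cyclically reduced word of length $n$. Thus $\rho$ is the empirical measure of $m$ independent samples from a measure $\sigma'$ of density $1+O(q^{-n/2})$ with respect to $\sigma_t$. This error is $o(\epsilon^3)$.

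By Hoeffding's inequality, (S1) fails with probability at most $2\exp(2B-m\epsilon^2/2)$. By Chernoff's inequality, (S2) fails with probability at most $4V\exp(-m\epsilon^2/(CV))$.

For (S3), a sample $(y,z)$ gives the matrix $X$ whose only nonzero entry is $(\#W_{t'}\,\#W_{t''})^{1/2}$, in position $(y,z)$. The norm of $\rho-\sigma'$ as a bilinear form on $L^2\times L^2$ is the operator norm of the average of $m$ independent copies of $X-\mathbb EX$. We have $\|X\|\le V$ and $\|\mathbb EXX^T\|,\|\mathbb EX^TX\|\le2V$. By the matrix Bernstein inequality~\cite[Theorem~1.6]{Tro}, this norm exceeds $\epsilon^3$ with probability at most $2V\exp(-m\epsilon^6/(CV))$. Otherwise $\rho-\sigma_t$ has norm at most $2\epsilon^3$ on $L^2\times L^2$. Under (S2) it has norm at most $3$ on $L^1\times L^\infty$ and on $L^\infty\times L^1$. The Riesz--Thorin theorem gives the bound $(6\epsilon^3)^{1/2}\le\epsilon$ for $r=4/3$ and $r=4$.

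All three probabilities tend to $0$ by \eqref{eq:budget}.
\end{proof}

\begin{conv}
From now on $\tau$ satisfies the sampling condition. The remaining arguments are deterministic.
\end{conv}

Condition (S1) concerns bounded functions and has an absolute error. We need a relative error, valid also when a few points are very far from the others.

\begin{lem}\label{lem:relative}
Let $Y$ be $\Delta$-small, $p\in\{2,4\}$, $0<s\le\infty$, $t\in I$ and $\rho=\rho_t^\pm$. Given points $o,x_y,x'_z\in Y$, put
\[
a_y=|o-x_y|_s,\quad b_z=|o-x'_z|_s,\quad R^p=\|a\|_p^p+\|b\|_p^p,\quad \Phi(y,z)=|x_y-x'_z|_s^p.
\]
Then
\[
(\rho-\sigma_t)(\Phi)=O\big(\theta R^p+(\Delta/\theta)^p\big).
\]
If $s<\infty$ and $w:W_{t'}\to\{0,1\}$, then
\[
(\rho-\sigma_t)(w\Phi)=O\big(\theta R^p+(\Delta/\theta)^p+\theta s^p\|w\|_1\big).
\]
\end{lem}

\begin{proof}
We prove both statements together, with $w=1$ in the first. Suppose first that $Y\in\mathcal Y$. We may assume that $R>0$. By the triangle inequality,
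\[
\Phi=a_y^p+b_z^p+\Psi,\qquad |\Psi|\le7(a_y^{p-1}b_z+a_yb_z^{p-1}).
\]
The term $wa^p$ contributes at most $\epsilon R^p$ by (S2), and so does $wb^p$ if $w=1$. For general $w$ we have $b\le s$, so by (S3) the term $wb^p$ contributes at most
\[
\epsilon\|w\|_2\|b^p\|_2\le\epsilon(s^p\|w\|_1+R^p).
\]

Call $y$ \emph{good} if $a_y\le R/\theta$, and call $z$ good if $b_z\le R/\theta$. On good pairs $\Phi=|x_y-x'_z|_{s'}^p$, where $s'=\min\{s,2R/\theta\}$. Apply Proposition~\ref{prop:count} and (S1) to the restriction of $w\Phi$ to good pairs, and (S3) to the restrictions of $wa^p$ and $wb^p$. This shows that the restriction of $w\Psi$ to good pairs contributes $O(\epsilon(R/\theta)^p)$. This is $O(\theta R^p)$, since $\epsilon$ is exponentially small.

For nonnegative $\phi,\psi$, \eqref{eq:prod} and (S3) give
\[
(\rho+\sigma_t)(\phi\otimes\psi)\le4\|\phi\|_1\|\psi\|_1+\epsilon\|\phi\|_r\|\psi\|_{r'}.
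\]
Let $i\in\{1,p-1\}$, and take $r=p/i$, $\phi=a^i1_{\{a>R/\theta\}}$ and $\psi=b^{p-i}$. Then $\|\phi\|_1\le\theta R^i$, $\|\phi\|_r\le R^i$ and $\|\psi\|_1\le\|\psi\|_{r'}\le R^{p-i}$. So the pairs in which $y$ is not good contribute $O(\theta R^p)$. The same holds for $z$.

In general, move the points to a member of $\mathcal Y$. This changes $R$ by at most $2\Delta$, and $\Phi(y,z)$ by at most $p\Delta(a_y+b_z+\Delta)^{p-1}$. By (S2) the mean of the last quantity under $\rho$ or $\sigma_t$ is $O(\Delta(R+\Delta)^{p-1})$. This is $O(\theta R^p)$ if $\Delta\le\theta R$, and $O((\Delta/\theta)^p)$ otherwise.
\end{proof}

\section{The Comparison Theorem}

Put $j=\lfloor n/2\rfloor$ and consider the following signed measures on $F$:
\[
\partial_t=\sigma_t-\sigma_{n-t},\qquad \nu=\tfrac12(\sigma_j+\sigma_{j+1}).
\]
By \eqref{eq:halves}, the sampling condition will make $\partial_t$ negligible. The next lemma converts this into almost invariance of $\nu$.

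\begin{lem}\label{lem:identity}
The measure $\sigma_1*\nu-\nu$ is a linear combination of the measures $\partial_t$ and $\sigma_1*\partial_t$, $t\in I$, with coefficients depending only on $q$.
\end{lem}

\begin{proof}
For $t\ge1$ we have
\begin{equation}\label{eq:hecke}
(q+1)\,\sigma_1*\sigma_t=(q+1)\,\sigma_t*\sigma_1=q\sigma_{t+1}+\sigma_{t-1}.
\end{equation}
It follows that
\begin{align*}
(q-1)(\sigma_{t+1}-\sigma_{t-1})&=(q+1)\,\sigma_1*\partial_t-q\partial_{t-1}-\partial_{t+1},\\
2(q+1)(\sigma_1*\nu-\nu)&=q(\sigma_{j+2}-\sigma_j)-(\sigma_{j+1}-\sigma_{j-1}).
\end{align*}
Substitute the first identity, with $t=j$ and $t=j+1$, into the second.
\end{proof}

We first deduce the quantitative form of Oppenheim's theorem~\cite{Opp} that we need.

\begin{lem}\label{lem:gap}
Let $\pi$ be an orthogonal representation of $G$ without nonzero invariant vectors. Then the spectrum of $T=\pi(\sigma_1)$ lies in $[-1,1-1/(2n^2)]$.
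\end{lem}

\begin{proof}
For a vector $\xi$ put $b_g=\pi(g)\xi-\xi$. The mean of $\|b_g\|^2$ under $\sigma_1$ is $2\langle\xi,(1-T)\xi\rangle$. By the triangle inequality its mean under $\sigma_t$ is at most $t^2$ times as large. Also
\[
\|b_{y^{-1}z}\|^2=\|b_y\|^2+\|b_z\|^2-2\langle b_y,b_z\rangle .
\]
Apply (S2) to the first two terms and (S3), coordinate by coordinate, to the third. With \eqref{eq:halves} we obtain
\[
|\langle\xi,\pi(\partial_t)\xi\rangle|\le C\epsilon n^2\langle\xi,(1-T)\xi\rangle\qquad(t\in I).
\]

By \eqref{eq:hecke}, $\pi(\sigma_t)=P_t(T)$ for a polynomial $P_t$. Put $P=(P_j+P_{j+1})/2$ and let $x$ be in the spectrum of $T$. Testing on approximate eigenvectors gives
\[
|P_t(x)-P_{n-t}(x)|\le C\epsilon n^2(1-x),\qquad 1-P(x)\le n^2(1-x).
\]
By Lemma~\ref{lem:identity}, $(1-x)|P(x)|\le C\epsilon n^2(1-x)$. So if $x\ne1$, then $P(x)\le1/2$ and $1-x\ge1/(2n^2)$. If $1$ were in the spectrum it would be isolated, hence an eigenvalue, and its eigenvectors would be invariant.
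\end{proof}

\begin{notation}[Sections]
Let $\Omega$ be a $G$-space. Let $\alpha$ be a cocycle into a second countable group that acts continuously by isometries on a separable metric space $Y$. A \emph{section} is a measurable map $f:\Omega\to Y$. The group $G$ acts on sections on the left by
\[
(gf)(\omega)=\alpha(\omega,g)f(\omega g).
\]
Given $p$ and $s$, the distance $D(h,f)=(\int|h-f|_s^p\,d\mu)^{1/p}$ is $G$-invariant. For a finitely supported signed measure $\chi$ on $F$ and a measurable $Z\subseteq\Omega$, put
\[
[h,f]^Z_\chi=\sum_g\chi(g)\int_Z|h-gf|_s^p\,d\mu,\qquad [h,f]_\chi=[h,f]_\chi^\Omega .
\]
The \emph{energy} of $f$ is $E(f)=[f,f]_{\sigma_1}$. By Minkowski's inequality,
\begin{equation}\label{eq:mink}
[f,f]_{\sigma_t}\le t^pE(f).
\end{equation}
\end{notation}

\begin{prop}[Comparison Theorem]\label{prop:main}
Let $Y$ be $\Delta$-small, $p\in\{2,4\}$ and $0<s\le\infty$. Let $f,h$ be sections for which
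\[
\mathcal E=\theta\big(n^pE(f)+D(f,h)^p\big)+(\Delta/\theta)^p
\]
is finite. Let $\chi$ be either $\partial_t$ with $t\in I$, or $\sigma_1*\nu-\nu$. Then $[h,f]_\chi=O(\mathcal E)$. If $s<\infty$, then also $[h,f]_\chi^Z=O(\mathcal E+\theta s^p\mu(Z))$ for every measurable $Z$.
\end{prop}

\begin{proof}
Since $\mu$ is invariant,
\[
\int_Z|h-y^{-1}zf|_s^p\,d\mu=\int1_Z(\omega y)\,|(yh)(\omega)-(zf)(\omega)|_s^p\,d\mu(\omega).
\]
For each $\omega$ apply Lemma~\ref{lem:relative} with
\[
o=f(\omega),\quad x_y=(yh)(\omega),\quad x'_z=(zf)(\omega),\quad w(y)=1_Z(\omega y).
\]
The integral of $\|w\|_1$ over $\Omega$ is $\mu(Z)$. The integral of $R^p$ is $O(n^pE(f)+D(f,h)^p)$, by \eqref{eq:mink} and the inequality $D(f,yh)\le D(f,yf)+D(f,h)$. This proves both estimates for $\chi=\rho_t^\pm-\sigma_t$, and then \eqref{eq:halves} gives them for $\chi=\partial_t$.

Next, $[h,f]^Z_{\sigma_1*\partial_t}$ is the average over $a\in A$ of $[a^{-1}h,f]^{Za}_{\partial_t}$, and $D(f,a^{-1}h)^p=O(E(f)+D(f,h)^p)$. So the estimates hold for $\sigma_1*\partial_t$. Lemma~\ref{lem:identity} finishes the proof.
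\end{proof}

\section{Sections of small energy}

We first show that every cocycle is square-integrable after a change of section. The idea is to replace $f(\omega)$ by a center of the points $(gf)(\omega)$, where $g$ has law $\nu$. This removes most of the long edges.

\begin{prop}\label{prop:int}
If $Y$ is $\Delta$-small and $\Omega$ is ergodic, then there is a section $f$ with $\int|f-af|^2\,d\mu<\infty$ for all $a\in A$.
\end{prop}

\begin{proof}
Take $p=4$ and $M=n^5$. Write $e_s(f)$ for the energy of $f$ at scale $s$, divided by $s^4$.

\smallskip
{\bf Claim.} Suppose that $e_s(f)\le e$, where $0<e\le n^{-5}$ and $(\Delta/(\theta s))^4\le\theta e$. Then there is a section $f'$ with
\[
\mu\{f'\ne f\}\le Cn^4e\qquad\text{and}\qquad e_{Ms}(f')\le M^{-3}e .
\]

To prove this, write $\ell(x,x')=|x-x'|_s/s$ and put
\[
U(\omega)=\inf_{x\in Y}\sum_g\nu(g)\,\ell(x,(gf)(\omega))^4 .
\]
By \eqref{eq:mink}, $\int U\le n^4e$. Using a countable dense subset of $Y$, choose a section $h$ such that
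\[
H:=\sum_g\nu(g)\,\ell(h,gf)^4\le U+\theta e .
\]
The triangle inequality in $L^4(\nu)$ gives
\begin{equation}\label{eq:near}
\int\ell(f,h)^4\le Cn^4e .
\end{equation}
For $a\in A$ put $H_a=\sum_g\nu(g)\,\ell(h,agf)^4$, and let $H'$ be the average of the $H_a$. The points $(agf)(\omega)$ are the images of the points $(gf)(\omega a)$ under the isometry $\alpha(\omega,a)$. Hence
\begin{equation}\label{eq:Ha}
H_a(\omega)\ge U(\omega a),\qquad \ell(h,ah)(\omega)\le H_a(\omega)^{1/4}+H(\omega a)^{1/4}.
\end{equation}
By Proposition~\ref{prop:main} with $\chi=\sigma_1*\nu-\nu$,
\begin{equation}\label{eq:HH}
\Big|\int(H'-H)\Big|\le C\theta n^4e,\qquad \Big|\int_Z(H'-H)\Big|\le C\theta(n^4e+\mu(Z)).
\end{equation}

We show that $U$ is rarely large. Let $T$ be the averaging operator of $\sigma_1$ on $L^2(\Omega)$, so that $TU\le H'$ by \eqref{eq:Ha}. Let $u_0=1/1000$. For $u\ge u_0$ the set $Z=\{U>u\}$ has measure at most $1000n^4e$. Since $\int(U-TU)=0$, \eqref{eq:HH} gives
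\[
\int_Z(U-TU)=\int_{\Omega\setminus Z}(TU-U)\le\int_{\Omega\setminus Z}(H'-H)+\theta e\le C\theta n^4e .
\]
Integrating over $u\in[u_0,2u_0]$, we obtain $\langle U^*,(1-T)U\rangle\le C\theta n^4e$, where $U^*=\min\{(U-u_0)_+,u_0\}$. Now $U^*$ is a nondecreasing $1$-Lipschitz function of $U$, so
\begin{align*}
\langle U^*,(1-T)U\rangle&=\frac12\avg_a\int\big(U^*(\omega)-U^*(\omega a)\big)\big(U(\omega)-U(\omega a)\big)\,d\mu\\
&\ge\langle U^*,(1-T)U^*\rangle\ \ge\ \frac{\operatorname{Var}(U^*)}{2n^2}.
\end{align*}
The last step uses ergodicity and Lemma~\ref{lem:gap}. Since $U^*$ vanishes on at least half of $\Omega$, we conclude that $\mu\{U\ge2u_0\}\le C\theta n^6e$.

Suppose that $U(\omega a)<2u_0$ and $\ell(h,ah)(\omega)=1$. Then $H(\omega a)<4^{-4}$, so $H_a(\omega)\ge(3/4)^4$ by \eqref{eq:Ha}, and $H_a(\omega)-U(\omega a)\ge1/4$. The function $H_a(\omega)-U(\omega a)$ is nonnegative, and its mean over $a$ and $\omega$ is $\int(H'-U)\le C\theta n^4e$. Therefore
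\begin{equation}\label{eq:long}
\avg_a\mu\{|h-ah|\ge s\}\le C\theta n^6e .
\end{equation}

Let $f'=h$ where $|f-h|\ge s$, and $f'=f$ elsewhere. By \eqref{eq:near}, $\mu\{f'\ne f\}\le Cn^4e$, and hence $e_s(f')\le Cn^4e$. Since $|f'-h|<s$, the inequality $|f'-af'|\ge3s$ implies $|h-ah|\ge s$. Splitting the edges at length $3s$ and using \eqref{eq:long}, we get
\[
e_{Ms}(f')\le(3/M)^4e_s(f')+C\theta n^6e\le C(n^{-16}+n^{-24})e\le M^{-3}e .
\]
This proves the Claim.

\smallskip
Start with any section $f_0$. Put $e_i=n^{-5}M^{-3i}$ and $s_i=M^is_0$. If $s_0$ is large enough, then $e_{s_0}(f_0)\le e_0$ by dominated convergence, and $(\Delta/(\theta s_i))^4\le\theta e_i$ for all $i$. The Claim yields sections $f_i$ with $e_{s_i}(f_i)\le e_i$ and $\mu\{f_{i+1}\ne f_i\}\le Cn^4e_i$. By the Borel--Cantelli lemma, $f_i(\omega)$ is almost surely eventually constant. Its limit $f$ satisfies $\mu\{|f-af|\ge s_i\}\le Cn^4e_i$ for all $i$ and $a$. Since $\sum s_{i+1}^2e_i<\infty$, the proposition follows.
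\end{proof}

To bound the energy we need a convexity property that CAT(0) spaces and hyperbolic groups have in common.

\begin{lem}\label{lem:bary}
Let $Y$ be a complete CAT(0) space, in which case put $\delta=0$, or a group with a $\delta$-hyperbolic word metric. Let $y_a\in Y$ for $a\in A$, and let $b$ minimize $\avg_a|b-y_a|^2$, with minimum $Q$. Then for all $x\in Y$ and $0<\gamma<1$,
\[
\avg_a|x-y_a|^2\ge Q+|x-b|^2-|x-b|\big(\gamma\sqrt Q+10\delta/\gamma\big).
\]
\end{lem}

\begin{proof}
In a CAT(0) space this follows from the variance inequality~\cite{Stu}. In the second case let $Q'$ be the left side, $r=|x-b|$ and $u=\lceil4\delta/\gamma\rceil\le5\delta/\gamma$. If $r\le u$, the assertion follows from $Q'\ge Q$.

Otherwise let $z$ be the vertex at distance $u$ from $b$ on a geodesic to $x$, and put $t=u/r$. By hyperbolicity $|z-y_a|\le l_a+2\delta$, where
\[
l_a=\max\{|b-y_a|-u,\ |x-y_a|-r+u\}.
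\]
This is the corresponding distance in the comparison tripod for $b,x,y_a$. So $0\le l_a\le|b-y_a|+u$, and, since a tripod is CAT(0),
\[
l_a^2\le(1-t)|b-y_a|^2+t|x-y_a|^2-t(1-t)r^2 .
\]
By the minimality of $b$,
\[
Q\le(1-t)Q+tQ'-t(1-t)r^2+4\delta(\sqrt Q+u)+4\delta^2 .
\]
Dividing by $t$ gives $Q'\ge Q+r^2-r(\gamma\sqrt Q+u+5\delta)$, as required.
\end{proof}

In the rest of this section $p=2$ and $s=\infty$.

\begin{prop}\label{prop:energy}
Let $Y$ and $\delta$ be as in Lemma~\ref{lem:bary}, with $Y$ being $\Delta$-small. Suppose that $G$ acts essentially freely on $\Omega$, and let $f_0$ be a section of finite energy. Then there is a section $f$ with $D(f,f_0)<\infty$ and
\[
\sqrt{E(f)}\le C(n^2\delta+\Delta/\theta).
\]
\end{prop}

\begin{proof}
Let $\gamma=\gamma_0/n$, where $\gamma_0>0$ is a small constant. The sections at finite distance from $f_0$ form a $G$-invariant complete metric space, on which $\sqrt E$ is continuous. By Ekeland's variational principle~\cite{Eke} it contains a section $f$ such that $\sqrt{E(f')}\ge\sqrt{E(f)}-\gamma D(f,f')$ for all $f'$. Put $e=\sqrt{E(f)}$ and $\zeta=\gamma e+10\delta/\gamma$. Then
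\begin{equation}\label{eq:eke}
E(f)-E(f')\le2\gamma e\,D(f,f').
\end{equation}

Let $b(\omega)$ and $Q(\omega)$ be given by Lemma~\ref{lem:bary} for the points $(af)(\omega)$, with $b$ chosen measurably. Then $\int Q\le e^2$ and $D(f,b)\le2e$. A Borel graph of degree at most $2k$ has a Borel coloring with $2k+1$ colors~\cite{KST}. So, up to a null set, $\Omega$ is partitioned into $2k+1$ sets $Z$ with $Z\cap Za=\emptyset$ for all $a\in A$. For such a set let $f_Z$ equal $b$ on $Z$ and $f$ elsewhere. By Lemma~\ref{lem:bary} and the Cauchy--Schwarz inequality,
\[
E(f)-E(f_Z)=2\int_Z\big(\avg_a|f-af|^2-Q\big)\ge2D(f,f_Z)^2-2\zeta D(f,f_Z).
\]
With \eqref{eq:eke} this gives $D(f,f_Z)\le2\zeta$. Hence $D(f,b)\le C\zeta$, and so $\int Q\ge e^2-Ce\zeta$.

Integrating Lemma~\ref{lem:bary} again, we find for any section $h$ in our space that
\[
\avg_aD(h,af)^2\ge e^2+D(h,f)^2-C\zeta\big(e+D(h,f)+\zeta\big).
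\]
Put $E_t=[f,f]_{\sigma_t}$. Take $h=g^{-1}f$ and average over $g\in W_t$. By \eqref{eq:hecke} and \eqref{eq:mink}, for $1\le t\le n$,
\[
\frac{qE_{t+1}+E_{t-1}}{q+1}\ge E_t+e^2-C\zeta(ne+\zeta).
\]
We may assume that $e\ge\delta/\gamma^2$, since otherwise we are done. Then $\zeta\le11\gamma e$, and for a suitable $\gamma_0$ the error term is at most $e^2/2$. Thus
\[
q(E_{t+1}-E_t)\ge(E_t-E_{t-1})+(q+1)e^2/2 .
\]
Since $E_1-E_0=e^2$, induction gives $E_{t+1}-E_t\ge e^2/2$ for $0\le t\le n$. Now $j+1>n-j-1$, so Proposition~\ref{prop:main} yields
\[
e^2/2\le E_{j+1}-E_{n-j-1}=[f,f]_{\partial_{j+1}}\le C\big(\theta n^2e^2+(\Delta/\theta)^2\big).
\]
As $\theta n^2\to0$, we conclude that $e\le C\Delta/\theta$.
\end{proof}

Any $G$-space $\Omega$ has the essentially free extension $\Omega'=\Omega\times[0,1]^G$, where $G$ acts on the second factor by the Bernoulli shift. Cocycles and sections over $\Omega$ pull back to $\Omega'$.

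\begin{cor}\label{cor:fixed}
Let $\Omega$ be ergodic and $N\le q^{cn}$. Every cocycle into $GL_N(\K)$ has a $G$-invariant section $\Omega\to Y_N(\K)$.
\end{cor}

\begin{proof}
Proposition~\ref{prop:int} gives a section $f_0$ of finite energy. Proposition~\ref{prop:energy}, with $\delta=\Delta=0$, gives an invariant section $f$ over $\Omega'$ with $D(f,f_0)<\infty$. For almost every $\omega$, the law of $f(\omega,\cdot)$ has finite second moment. Its barycenter~\cite{Stu} is the required section.
\end{proof}

\section{Rigidity of cocycles}

Let $\alpha$ be a cocycle into a countable group $\Lambda$, and let $X$ be a countable set on which $\Lambda$ acts. The formula $(\omega,x)g=(\omega g,\alpha(\omega,g)^{-1}x)$ defines a measure preserving action of $G$ on $\Omega\times X$, and so an orthogonal representation $\pi$ on $L^2(\Omega\times X)$. The next lemma is standard; compare \cite{Zim,Fur}.

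\begin{lem}\label{lem:reduce}
Let $\Omega$ be ergodic.
\begin{enumerate}
\item Suppose that $M$ is a measurable map from $\Omega$ to the nonempty finite subsets of $\Lambda$, with $M(\omega)=\alpha(\omega,g)M(\omega g)$. Then $\alpha$ is finite.
\item If $L^2(\Omega\times\Lambda)$ has a nonzero invariant vector, then $\alpha$ is finite.
\item Every $\alpha$ is cohomologous into a finitely generated subgroup.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By ergodicity $M(\omega)=\varphi(\omega)M_0$ for a fixed finite set $M_0$. Then $\varphi$ conjugates $\alpha$ into the stabilizer of $M_0$, which is finite.

(2) If $\xi$ is such a vector, apply (1) to the set on which $|\xi(\omega,\cdot)|$ attains its maximum.

(3) If $\Lambda_1$ is a large enough finitely generated subgroup, the indicator function of $\Omega\times\{\Lambda_1\}$ in $L^2(\Omega\times\Lambda/\Lambda_1)$ is as nearly invariant as we wish. By Lemma~\ref{lem:gap} it is close to an invariant unit vector $\xi$. By ergodicity almost every $\xi(\omega,\cdot)$ has norm $1$. So $\xi(\omega,\cdot)^2>1/2$ on at most one coset $\varphi(\omega)\Lambda_1$. Such a coset exists on an invariant set of positive measure, hence almost everywhere. Then $\varphi$ conjugates $\alpha$ into $\Lambda_1$.
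\end{proof}

\begin{prop}\label{prop:short}
Let $\Omega$ be any $G$-space and let $\alpha$ be a cocycle into $\Lambda\in\mathcal L_n$ with $\int|\alpha(\omega,a)|\,d\mu\le L$ for all $a\in A$. Then $L^2(\Omega\times\Lambda)$ has a nonzero invariant vector.
\end{prop}

\begin{proof}
Put $s=4nL$, $J=\lceil L^2\rceil$ and
\[
\psi(g)=\frac1s\int\min\{|\alpha(\omega,g)|,s\}\,d\mu .
\]
Extend $\psi$ linearly to measures on $F$. Note that $\int|\alpha(\omega,g)|\,d\mu\le|g|L$, so $\psi(\nu)\le1/4$.

Let $g\in F$ with $|g|\le J$, and let $t\in I$. For $y\in W_{t'}$ and $z\in W_{t''}$,
\[
\psi(gy^{-1}z)=\frac1s\int|\alpha(\omega,yg^{-1})-\alpha(\omega,z)|_s\,d\mu .
\]
For fixed $\omega$, replace by the identity those elements $\alpha(\omega,yg^{-1})$ and $\alpha(\omega,z)$ that are longer than $L^6$. The integrand divided by $s$ becomes a member of $\mathcal F_t$. By Markov's inequality, for each $y$ and each $z$ a replacement occurs on a set of $\omega$ of measure at most $(J+n)L/L^6=O(L^{-3})$. So (S1) and \eqref{eq:halves} give
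\[
\psi(g*\partial_t)=O(\epsilon+L^{-3})=O(L^{-3}).
\]
By Lemma~\ref{lem:identity}, $\psi(g*(\sigma_1*\nu-\nu))=O(L^{-3})$ for $|g|<J$.

Let $\kappa=(\sigma_0+\sigma_1)/2$. Then
\[
\kappa^{*J}*\nu-\nu=\frac12\sum_{i=0}^{J-1}\kappa^{*i}*(\sigma_1*\nu-\nu),
\]
so $\psi(\kappa^{*J}*\nu)\le1/4+O(JL^{-3})\le1/2$. Thus, if $g$ has law $\kappa^{*J}*\nu$ and $\omega$ has law $\mu$, then $|\alpha(\omega,g)|\le s$ with probability at least $1/2$.

Let $\xi_0$ and $\xi_1$ be the indicator functions of $\Omega\times\{1\}$ and $\Omega\times\{x:|x|\le s\}$. If there were no invariant vector, Lemma~\ref{lem:gap} would give
\begin{align*}
\frac12\le\langle\xi_0,\pi(\kappa)^J\pi(\nu)\xi_1\rangle&\le\Big(1-\frac1{4n^2}\Big)^J(2m+1)^{s/2}\\
&\le\exp\Big(-\frac{L^2}{4n^2}+Cn^2L\Big).
\end{align*}
This is false for large $n$, because $L$ grows exponentially.
\end{proof}

Theorem~\ref{D} follows from Propositions~\ref{prop:generic} and~\ref{prop:short} and Lemma~\ref{lem:reduce}(2).

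To pass from valued fields to arbitrary fields we use the strong discrete embeddability of finitely generated fields, proved by Guentner, Tessera and Yu~\cite[Section~3]{GTY}.

\begin{lem}\label{lem:gty}
Let $\mathcal A$ be a finitely generated integral domain with field of fractions $\K$. There is a finite set $\mathcal N$ of discrete absolute values on $\K$ with the following property. For every $b$ there is a finite set $\mathcal M$ of absolute values coming from embeddings $\K\to\mathbb C$ such that, for every $b'$, the set
\[
\{x\in\mathcal A:\ |x|_v\le b\text{ for all }v\in\mathcal N,\ \ |x|_v\le b'\text{ for all }v\in\mathcal M\}
\]
is finite.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{A}]
By Proposition~\ref{prop:generic} we may assume the sampling condition.

(1) Let $Y=\Lambda$, which is $O(n\delta)$-small. Propositions~\ref{prop:int} and~\ref{prop:energy} give a section $f$ over $\Omega'$ with $\sqrt{E(f)}\le Cn^{31}\delta$. The cocycle $\alpha'(\omega,g)=f(\omega)^{-1}\alpha(\omega,g)f(\omega g)$ over $\Omega'$ satisfies
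\[
\int|\alpha'(\omega,a)|\le\sqrt{2kE(f)}\le Cn^{31}q^{cn}\le L .
\]
By Proposition~\ref{prop:short} the representation of $\alpha'$ on $L^2(\Omega'\times\Lambda)$ has a nonzero invariant vector. That of $\alpha$ is equivalent to it, so it has one too, say $\xi$. Taking the $L^2$-norm of $\xi$ along the factor $[0,1]^G$ gives a nonzero invariant vector in $L^2(\Omega\times\Lambda)$. By Lemma~\ref{lem:reduce}(2), $\alpha$ is finite.

(3) Corollary~\ref{cor:fixed} gives an invariant section of norms. If $\K$ is $\mathbb R$ or $\mathbb C$, then $GL_N(\K)$ is transitive on $Y_N(\K)$, so $\alpha$ is cohomologous into the orthogonal or unitary group. Otherwise the unit balls of the norms form an invariant section of lattices. The group $GL_N(\K)$ is transitive on the countable set of lattices, with compact stabilizers, and the assertion follows.

(2) By Lemma~\ref{lem:reduce}(3) we may assume that $\Lambda\le GL_N(\mathcal A)$ for a finitely generated domain $\mathcal A$ with field of fractions $\K$. Let $v$ be an absolute value on $\K$ of either kind in Lemma~\ref{lem:gty}. Apply Corollary~\ref{cor:fixed} over the completion, and let $c_v(\omega)$ be the distance from the invariant section to the standard norm. Then $\alpha(\omega,g)$ moves the standard norm by at most $c_v(\omega)+c_v(\omega g)$, so its entries $x$ satisfy
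\[
|x|_v\le\exp\big(c_v(\omega)+c_v(\omega g)\big).
\]
Choose a set of positive measure on which the functions $c_v$, $v\in\mathcal N$, are bounded. This determines $b$, and then $\mathcal M$. Choose a subset $Z$ of positive measure on which the functions $c_v$, $v\in\mathcal M$, are bounded as well. By Lemma~\ref{lem:gty}, the set
\[
\Sigma=\{\alpha(\omega,g):\omega\in Z,\ \omega g\in Z\}
\]
is finite. Put $M(\omega)=\{\alpha(\omega,g):\omega g\in Z\}$. By ergodicity, for almost every $\omega$ there is $g_0$ with $\omega g_0\in Z$, and then $\emptyset\ne M(\omega)\subseteq\alpha(\omega,g_0)\Sigma$. The cocycle identity gives $M(\omega)=\alpha(\omega,g)M(\omega g)$. By Lemma~\ref{lem:reduce}(1), $\alpha$ is finite.
\end{proof}

\section{Subgroups of finite index and incompressibility}

\begin{lem}\label{lem:induce}
Suppose that every cocycle into $\Lambda$ over an ergodic $G$-space is finite. Then every homomorphism $\psi$ from a subgroup $H$ of finite index in $G$ to $\Lambda$ has finite image.
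\end{lem}

\begin{proof}
Let $\Omega=H\backslash G$, and choose coset representatives $t(\omega)$ with $t(H)=1$. Then
\[
\alpha(\omega,g)=\psi\big(t(\omega)\,g\,t(\omega g)^{-1}\big)
\]
is a cocycle, and $\alpha(H,h)=\psi(h)$ for $h\in H$. If $\varphi$ conjugates $\alpha$ into a finite subgroup $\Lambda_0$, then $\varphi(H)^{-1}\psi(H)\varphi(H)\le\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $c$ be half of the constant given by Theorem~\ref{A} for $\eta=1/2$. Part (1) follows from Theorem~\ref{A}(2) and Lemma~\ref{lem:induce}, applied to the image of the homomorphism.

For part (2), with probability tending to $1$ the group $G'$ is torsion-free and $\delta$-hyperbolic with $\delta=O(n')\le q^{2cn}$. Condition on $G'$ and take $\mathcal L_n=\{G'\}$. Since Proposition~\ref{prop:generic} is uniform in the list, Theorem~\ref{A}(1) and Lemma~\ref{lem:induce} apply with probability tending to $1$. The only finite subgroup of $G'$ is trivial.
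\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Disregarding empty relators, there are at most $\exp(O(nm^{1-\eta}))$ presentations of size at most $m^{1-\eta}$. There are fewer than $2^{m^{1-\eta}+1}$ presentations of Kolmogorov complexity at most $m^{1-\eta}$. Let $\mathcal L_n$ consist of the groups given by presentations of either kind with at most $m$ generators. For large $n$ this list is $(\eta/2)$-short. Let $c$ be the constant of Theorem~\ref{A} for $\eta/2$. By Theorem~\ref{A}(1) and Lemma~\ref{lem:induce}, for generic $\tau$ no subgroup of finite index in $G_\tau$ has an infinite image in a $q^{cn}$-hyperbolic member of $\mathcal L_n$. So $\Pi$ is not among these presentations.
\end{proof}

\end{document}
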